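\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\LL{\mathbb{L}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\ba{\mathbf{a}}
\newcommand\bL{\mathbf{L}}
\newcommand\bS{\mathbf{S}}
\newcommand\bX{\mathbf{X}}
\newcommand\by{\mathbf{y}}
\newcommand\fF{\mathfrak{F}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}
\newcommand\su{\mathfrak{su}}
\newcommand\sB{\mathscr{B}}
\newcommand\sD{\mathscr{D}}
\newcommand\sE{\mathscr{E}}
\newcommand\sM{\mathscr{M}}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
\newcommand\SO{\operatorname{SO}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\tr{\operatorname{tr}}
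\newcommand\diag{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Excision and superconformal simple type]
{Excision for SO(3) monopoles and superconformal simple type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Mari\~no, Moore, and Peradze that every closed, oriented, smooth four-manifold with $b^+>1$ and Seiberg--Witten simple type has superconformal simple type. Feehan and Leness obtained this for $b^1=0$, assuming a hypothesis on gluing maps for $\SO(3)$ monopoles. We need neither assumption. We show that the contribution of a Seiberg--Witten stratum to the $\SO(3)$-monopole cobordism is governed by a cut-and-paste invariant, and hence by characteristic numbers. The Fintushel--Stern bound on the number of basic classes follows, as does Witten's Conjecture for manifolds of simple type with $b^1=0$.
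\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a closed, connected, oriented, smooth four-manifold with Euler characteristic $e(X)$, signature $\sigma(X)$, and intersection form $Q_X$, and set
\[
c_1^2(X):=2e(X)+3\sigma(X),\quad
\chi_h(X):=\tfrac14(e(X)+\sigma(X)),\quad
c(X):=\chi_h(X)-c_1^2(X).
\]
Suppose that $b^+(X)>1$. We say that $X$ has \emph{Seiberg--Witten simple type} if all Seiberg--Witten invariants defined by moduli spaces of positive dimension vanish. When $b^1(X)>0$, this includes the invariants involving $H_1(X)$. As in \cite{FL8}, $X$ is \emph{standard} if $b^1(X)=0$ and $b^+(X)\ge3$ is odd.

For $X$ of simple type and a characteristic class $w_0\in H^2(X;\ZZ)$, put
\begin{equation}\label{eq:series}
\bS_X(h):=\sum_{\fs}(-1)^{\frac12(w_0^2+w_0\cdot c_1(\fs))}SW_X(\fs)\exp\langle c_1(\fs),h\rangle,
\qquad h\in H_2(X;\CC),
\end{equation}
the sum being over spin$^c$ structures. Changing $w_0$ affects only the overall sign. The manifold has \emph{superconformal simple type} if $\bS_X$ has no Taylor terms of degree at most $c(X)-4$. Mari\~no, Moore, and Peradze conjectured that this always holds \cite[Conjecture 3.3]{MMPdg}, \cite[Conjecture 7.8.1]{MMPhep}. We prove their conjecture.

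\begin{thm}\label{thm:main}
Let $X$ be a closed, connected, oriented, smooth four-manifold with $b^+(X)>1$ and Seiberg--Witten simple type. Then $X$ has superconformal simple type. More precisely, $\bS_X$ vanishes at the origin to order at least $c(X)-2$.
\end{thm}

The order is attained by the elliptic surfaces $E(n)$. Feehan and Leness \cite[Theorem 1.1]{FL8} reached the same conclusion for standard $X$, conditionally on the hypothesis that certain local gluing maps parametrize neighborhoods of the Seiberg--Witten strata in the Uhlenbeck compactification of the moduli space of $\SO(3)$ monopoles. Theorem \ref{thm:main} removes that hypothesis and allows any $b^1(X)$. We do not prove the gluing hypothesis itself: our argument never parametrizes these neighborhoods.

\subsection{Background and applications}
The conjecture was verified for complex surfaces in \cite{MMPdg,MMPhep}. Feehan, Kronheimer, Leness, and Mrowka \cite{FKLM} proved it for abundant manifolds, assuming that strata with zero Seiberg--Witten invariant do not contribute to the $\SO(3)$-monopole cobordism of Pidstrigach and Tyurin \cite{PT}. The result of \cite{FL8} rests on the link-pairing formula of \cite{FL5}, which is where the gluing hypothesis enters. G\"ottsche, Nakajima, and Yoshioka \cite{GNY} derived the conjecture for standard manifolds from a conjectural extension of Mochizuki's formula. Chen \cite{Chen} approached the analogous problem for anti-self-dual connections through a bubble-tree compactification. None of these conditional results is assumed here.

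Let $B(X)$ be the set of classes $c_1(\fs)$ with $SW_X(\fs)\neq0$. Our first application is the bound conjectured by Fintushel and Stern \cite{FS}, whose deduction from superconformal simple type is due to \cite{MMPhep}.

\begin{cor}\label{cor:basic}
Let $X$ be as in Theorem \ref{thm:main}. If $\bS_X\not\equiv0$, as is the case when $B(X)\ne\varnothing$ and $H^2(X;\ZZ)$ is torsion-free, then $|B(X)/\{\pm1\}|\ge[c(X)/2]$.
\end{cor}

Our method also gives an unconditional proof of the $\SO(3)$-monopole cobordism formula for manifolds of simple type (Theorem \ref{thm:cobordism}). Feehan and Leness showed in \cite{FL7} that this formula and superconformal simple type together imply the conjecture of Witten \cite{Witten} on the Donaldson series $\mathbf D^w_X$. We therefore obtain the following.

\begin{cor}[Witten's Conjecture]\label{cor:Witten}
A standard four-manifold $X$ of Seiberg--Witten simple type has Kronheimer--Mrowka simple type, and for every $w\in H^2(X;\ZZ)$,
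\[
\mathbf D_X^w(h)=2^{2-c(X)}e^{Q_X(h)/2}\sum_\fs(-1)^{\frac12(w^2+w\cdot c_1(\fs))}SW_X(\fs)e^{\langle c_1(\fs),h\rangle}.
\]
\end{cor}

Several ideas below are borrowed. Fixing a gauge by an eigensection of the covariant Laplacian is a device from lattice gauge theory \cite{VW}. Equivariant Euler classes of Fredholm sections are treated in \cite{CMS}, and the relation between cutting and pasting and bordism in \cite{KKNO}. The passage from bordism invariance to a product formula follows \cite{EGL}, and was applied to Mochizuki's formula in \cite{GNY}. The use of blown-up examples to obtain difference equations for universal coefficients comes from \cite{FL7}.

\subsection{Outline}
Section \ref{sec:prelim} recalls the facts we need about monopoles, none of which depends on the gluing hypothesis. In Section \ref{sec:local} we add an auxiliary field to the $\SO(3)$-monopole equations. This lets us deform the equations freely near a Seiberg--Witten stratum and define a local invariant which computes the contribution of that stratum. In Section \ref{sec:excision} we prove that the local invariant is unchanged by cutting and pasting. The idea is that $\ell$ bubbles cannot occupy all of $4\ell+2$ parallel collars, and that the equations can be deformed so that solutions are exactly trivial in the middle of some unoccupied collar. In Section \ref{sec:relation} we count the ends of a one-dimensional moduli space and obtain an explicit relation among Seiberg--Witten invariants. Section \ref{sec:classes}, which is needed only for Corollary \ref{cor:Witten}, adds the Donaldson cohomology classes. Section \ref{sec:proof} completes the proofs.

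\section{Preliminaries}\label{sec:prelim}
In this section $X$ is connected and $b^+(X)>1$.

\subsection{Seiberg--Witten invariants}
For a spin$^c$ structure $\fs$ with $K=c_1(\fs)$, the Seiberg--Witten moduli space $M_\fs$ is a closed, oriented manifold of dimension $\frac14(K^2-c_1^2(X))$. It lies in the space $\sB_\fs\simeq\Jac(X)\times\CC\PP^\infty$ of gauge-equivalence classes of pairs with non-zero spinor. Simple type means that $[M_\fs]=0$ in $H_*(\sB_\fs;\QQ)$ whenever $\dim M_\fs>0$. In dimension zero, $SW_X(\fs)$ is the signed count of points. If $\chi_h(X)\notin\ZZ$ then no moduli space has dimension zero and $\bS_X=0$, so we assume $\chi_h(X)\in\ZZ$.

We use three standard facts. First, conjugation multiplies $SW_X$ by $(-1)^{\chi_h(X)}$ \cite[Corollary 6.8.4]{Morgan}, so
\begin{equation}\label{eq:parity}
\bS_X(-h)=(-1)^{c(X)}\bS_X(h).
\end{equation}
Second, the blow-up $\widetilde X$ of a manifold of simple type has simple type \cite[Section 2]{OS}, and if $\eps\in H^2(\widetilde X;\ZZ)$ is the exceptional class, then
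\begin{equation}\label{eq:blowup}
\bS_{\widetilde X}(h)=\pm2\sinh\langle\eps,h\rangle\,\bS_X(h),\qquad c(\widetilde X)=c(X)+1.
\end{equation}
Third, $E(n)$ has simple type, $\chi_h=c=n$, and $\bS_{E(n)}(h)=\pm(2\sinh\langle f,h\rangle)^{n-2}$, where $f$ is the fiber class \cite{FSrat}.

\subsection{$\SO(3)$ monopoles}
Let $w,\La\in H^2(X;\ZZ)$, with $w_0:=w-\La$ characteristic. Call $w$ \emph{admissible} if it is odd on some spherical homology class. Then no $\SO(3)$ bundle with $w_2\equiv w$ is flat, and no class congruent to $w$ modulo two is torsion.

Given an integer $p_1\equiv w^2\pmod4$, choose a spin$^c$ structure $(W^\pm,\rho)$ and a Hermitian rank-two bundle $E$ with $c_1(E)=w$, $c_1(W^+)+c_1(E)=\La$, and $p_1(\su(E))=p_1$. These define a spin$^u$ structure $\ft=W\otimes E$. An $\SO(3)$ monopole is a connection $A$ on $E$, with fixed determinant, and a section $\Phi$ of $W^+\otimes E$ such that
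\[
F_A^+-\tau q(\Phi)=0,\qquad D_A\Phi+\rho(\vartheta)\Phi=0.
\]
Here $F_A$ is the trace-free curvature, $q(\Phi)=\rho^{-1}(\Phi\otimes\Phi^*)_{00}$, $\tau$ is an automorphism of $\wedge^+$ close to the identity, and $\vartheta$ is a complex one-form. The circle acts on the moduli space $\sM_\ft$ by scalar multiplication on $\Phi$. Put
\begin{gather*}
d_a:=-p_1-3\chi_h,\qquad n_a:=\tfrac14(p_1+\La^2-c_1^2+8\chi_h),\\
\ell(\ft,\fs):=\tfrac14\big((K-\La)^2-p_1\big),\qquad o(\fs):=\tfrac14(w_0+K)^2 .
\end{gather*}
Because $K^2\equiv w_0^2\pmod 8$, the sign $(-1)^{o(\fs)}$ is the one appearing in \eqref{eq:series}.

\begin{thm}[\cite{Feehan,FL1,FL2a,FL2b,Teleman}, {\cite[Section 2]{KM}}]\label{thm:known}
If $w$ is admissible and the parameters are generic, then the following hold.
\begin{enumerate}
\item The space of ideal monopoles, $\bigcup_{k\ge0}\sM_{\ft(k)}\times\Sym^k(X)$, where $p_1(\ft(k))=p_1+4k$, is compact in the Uhlenbeck topology.
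\item Its fixed set is the disjoint union of the space of ideal anti-self-dual connections and finitely many spaces $F_\fs:=M_\fs\times\Sym^{\ell(\ft,\fs)}(X)$ with $\ell(\ft,\fs)\ge0$. The anti-self-dual moduli space at level $k$ has dimension $2d_a-8k$, and is empty if this is negative. Each $M_\fs$ is a regular, perturbed Seiberg--Witten moduli space without zero-section points, cobordant in $\sB_\fs$ to the usual one.
\item Away from the fixed set, $\sM_{\ft(k)}$ is regular of dimension $2d_a+2n_a-6k$.
\item A homology orientation and $w$ orient the determinant lines at all levels, compatibly with the grafting of instantons \cite{Don}. Along $M_\fs$, this orientation is $\pm(-1)^{o(\fs)}$ times the product of the Seiberg--Witten orientation and the complex orientation of the normal complex. The sign $\pm$ depends only on $e(X)$, $\sigma(X)$, and $\La^2$.
\end{enumerate}
\end{thm}

\section{The local invariants}\label{sec:local}
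We now allow $X$ to be disconnected, with arbitrary Betti numbers. Let $\bX=(X,\fs,L)$, where $\fs=(W^\pm,\rho)$ is a spin$^c$ structure and $L$ is a Hermitian line bundle, and put $K=c_1(\fs)$ and $\La=K+c_1(L)$. Choose a metric, a spin connection, a connection on $L$, a form $\vartheta$, and an endomorphism $\tau$ of $\wedge^+$ with $\langle\tau\,\cdot,\cdot\rangle\ge0$. All rank-two bundles will have determinant $L$, their connections will induce the chosen one on $L$, and gauge transformations will have determinant one.

\subsection{The extended equations}
Let $P$ be a closed, oriented manifold and $\LL\to P\times X$ a Hermitian line bundle whose restrictions $\LL_y$ to $\{y\}\times X$ are topologically trivial. Put $E_y=\LL_y\oplus(L\otimes\LL_y^{-1})$. A \emph{background} is a smooth family of diagonal connections $A_y$ on $E_y$ and sections $\Phi_y$ of $W^+\otimes\LL_y$. It need not satisfy any equation.

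For a rank-two bundle $E$, let $\HH(E_y,E)$ be the bundle of real multiples of special unitary maps $E_y\to E$. It has real rank four, and restriction identifies it with $\Hom(\LL_y,E)$. A \emph{configuration of charge $\ell$} over $y$ is a triple $\ba=(A,\Phi,\gamma)$ on any $E$ with $\langle c_2(E),[X]\rangle=\ell$, where $\gamma$ is a section of $\HH(E_y,E)$ that is not identically zero on any component of $X$. The gauge group acts freely on configurations. We complete $A$ and $\Phi$ in $L^2_k$, and $\gamma$ and the gauge group in $L^2_{k+1}$, for a large $k$.

Let $\nabla\gamma$ be the derivative defined by $A$ and $A_y$, and introduce the gauge-invariant fields
\[
\xi(\ba):=\big(\operatorname{Im}(\gamma^*\nabla\gamma),\ \gamma^*\Phi-\Phi_y,\ |\gamma|^2-1\big),
\qquad
\zeta(\ba):=\tr_E(\Phi\Phi^*)-\Phi_y\Phi_y^*,
\]
where $\operatorname{Im}$ is the component in $\su(E_y)$. These are sections of bundles that do not depend on $E$. We have $\xi=0$ exactly when $\ba$ is equivalent to the background $(A_y,\Phi_y,1)$.

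Let $e^{i\theta}$ act by $\Phi\mapsto e^{i\theta}\Phi$ and $\gamma\mapsto\gamma\diag(e^{i\theta},e^{-i\theta})$. On gauge-equivalence classes this is an action of $\TT=S^1/\{\pm1\}$. The field $\xi$ splits into a \emph{fixed part} and a \emph{moving part} $\xi^{\rm mov}$ of weight one. The latter consists of the off-diagonal part of the first entry and the second component of the spinor. We study the equations
\begin{equation}\label{eq:ext}
F_A^+-\tau q(\Phi)=\gamma\omega_1\gamma^*,\qquad
D_A\Phi+\rho(\vartheta)\Phi=\gamma\omega_2,\qquad
\nabla^*\nabla\gamma=\gamma\omega_3,
\end{equation}
where $\omega=(\omega_1,\omega_2,\omega_3)$ is a smooth section of
$(\wedge^+\otimes\su(E_y))\oplus(W^-\otimes E_y)\oplus\HH(E_y,E_y)$.

Where $\gamma$ is invertible, $\gamma/|\gamma|$ fixes the gauge and \eqref{eq:ext} can be solved for $\omega$. Thus, near the background, $\xi$ is a chart and \eqref{eq:ext} reads $\fF(\xi)=\omega$ for a nonlinear differential operator $\fF$. Up to lower-order terms, its linearization at $0$ is
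\begin{equation}\label{eq:lin}
(d_{A_y}^+\oplus d_{A_y}^*)\oplus D_{A_y}\oplus\tfrac12\Delta .
\end{equation}
In particular, the imaginary part of the third equation is the Coulomb condition.

\begin{defn}\label{def:problem}
A \emph{local problem} consists of the preceding data, real vector bundles $V,V'\to P$ with trivial $\TT$ action, and the equations \eqref{eq:ext} together with an equation $\varpi=0$ in $V'_y$, for unknowns $y\in P$, $v\in V_y$, and $[\ba]$. Here $\omega$ and $\varpi$ are smooth, equivariant functions of $y$, $v$, and finitely many $L^2$ inner products of $\xi$ and $\zeta$ with smooth sections. We require, for every $y$, that the background with $v=0$ be a solution, and that the fixed part of the linearization in $(\xi,v)$ there be an isomorphism.
\end{defn}

No condition is imposed on the moving part of the linearization. It is complex linear, and we write $r$ for its complex index. We measure distance from the background by
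\[
\varrho:=\|\xi\|_{L^2}^2+\|\zeta\|_{L^2}^2+|v|^2 .
\]
Only solutions with $\varrho$ small will matter.

\subsection{Compactness}
An \emph{ideal solution} of charge $\ell$ is a solution of charge $\ell-j$ together with $j\geq 0$ unordered points of $X$, called bubbles. Uhlenbeck convergence is defined as usual, with $\gamma$ also converging smoothly away from the bubbles.

\begin{prop}\label{prop:compact}
Let $\ba_i$ be solutions of \eqref{eq:ext} of charge $\ell$, with $\omega$ bounded in $C^\infty$ and $\Phi,\gamma$ bounded in $L^2$. Then a subsequence converges to an ideal solution of \eqref{eq:ext} for the limiting $y$ and $\omega$. Along it, $\gamma$ and $\Phi$ are uniformly bounded, $\xi$ and $\zeta$ converge in $L^2$, and the forms $\tr(F_A\wedge F_A)/8\pi^2$ converge as measures to that of the limit plus the Dirac masses at the bubbles.
\end{prop}

\begin{proof}
The third equation gives $\frac12\Delta|\gamma|^2+|\nabla\gamma|^2\le C|\gamma|^2$, so $\gamma$ is uniformly bounded by the mean value inequality. In the Weitzenb\"ock formula for $\Phi$, the quartic term is non-negative by the condition on $\tau$. Hence
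\[
\tfrac12\Delta|\Phi|^2+|\nabla\Phi|^2\le C|\Phi|\big(|\Phi|+|\gamma|+|\nabla\Phi|+|\nabla\gamma|\big).
\]
Adding the two inequalities, we find that $U=|\Phi|^2+|\gamma|^2$ satisfies
\begin{equation}\label{eq:U}
\Delta U+|\nabla\Phi|^2+|\nabla\gamma|^2\le CU.
\end{equation}
So $\Phi$ and $F_A^+$ are uniformly bounded, and $\nabla\Phi$ and $\nabla\gamma$ are bounded in $L^2$. The Chern--Weil formula then bounds $c_2(E)$ on each component and bounds $\|F_A\|_{L^2}$.

On a ball of small energy, use the Coulomb gauge of \cite{Uh82}. The connection form $a$ satisfies $d^*a=0$ and $d^+a+(a\wedge a)^+\in L^\infty$, and is small in $L^4$. It is therefore bounded in $L^p_1$ on smaller balls for all $p<\infty$. Bootstrapping in \eqref{eq:ext} bounds all derivatives of $(a,\Phi,\gamma)$. The patching argument of \cite[Section 4.4]{DK} gives smooth convergence, modulo gauge, off a finite set.

Near a point of that set the limit has finite energy. By \cite[Theorem 2.1]{Uh85} its connection extends as an $L^2_1$ connection, which we put in Coulomb gauge on a small ball. The fields $\Phi$ and $\gamma$ are bounded and lie in $L^2_1$, so the equations hold weakly across the point. The same bootstrap shows that the limit is smooth. The mass lost at the point is a relative Chern number, and it is positive because $F_A^+$ does not concentrate.

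Finally, multiplying \eqref{eq:U} by the square of a cutoff function and integrating bounds $\int|\nabla\gamma|^2$ over a ball of radius $\delta$ by $C\delta^2$. Together with the uniform bounds, this gives the convergence of $\xi$ and $\zeta$ in $L^2$.
\end{proof}

Consequently, for a local problem and small $\epsilon>0$, the ideal solutions of charge $\ell$ with $\varrho\le\epsilon$ form a compact space on which $\varrho$ is continuous.

\begin{lem}\label{lem:isolation}
For small $\epsilon$, an ideal solution of charge $\ell$ with $0<\varrho\le\epsilon$ has $\xi^{\rm mov}\ne0$. The same $\epsilon$ works throughout a compact family of local problems.
\end{lem}

\begin{proof}
By the third equation in \eqref{eq:ext} and Aronszajn's theorem \cite{Aron}, $\gamma$ vanishes to finite order at each of its zeros. Thus
\begin{equation}\label{eq:ae}
\gamma\ne0\quad\text{almost everywhere.}
\end{equation}
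Suppose there are solutions with $\xi^{\rm mov}=0$ and $0<\varrho\to0$, and discard their bubbles. Where $\gamma\ne0$ the connection is diagonal, so the components of $F_A$ commute everywhere.

If $\sup|F_A|$ were unbounded, rescaling at a maximum would produce a non-flat, finite-energy, anti-self-dual connection on $\RR^4$ with commuting curvature components. Its Weitzenb\"ock formula would read $\nabla^*\nabla F=0$. Then $|F|^2$ would be subharmonic and integrable, hence zero, a contradiction.

So a subsequence converges smoothly to a background. Its terms eventually lie in the fixed part of the chart $\xi$. There the inverse function theorem forces $(\xi,v)=0$, and so $\varrho=0$.
\end{proof}

\subsection{Definition and invariance}\label{subsec:def}
By Lemma \ref{lem:isolation} and compactness, there is a map $\pi$ to $\CC^M$, given by finitely many Hermitian inner products of $\xi^{\rm mov}$ with smooth sections, which has no zero on the ideal solutions with $\varrho=\epsilon$. Introduce a variable $u\in S^{2N+1}$, on which $\TT$ acts with weight one, and consider the system
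\begin{equation}\label{eq:pert}
\text{\eqref{eq:ext} with $\omega+f_1(y,u)$ in place of $\omega$},\qquad
\varpi=f_2(y,u),\qquad \pi=f_3(y,u),
\end{equation}
on the region $\varrho\le\epsilon$, modulo $\TT$. The $f_i$ are small, smooth, equivariant perturbations. By Proposition \ref{prop:compact}, the ideal solutions form a compact subset of $\{\varrho<\epsilon\}$.

Modulo gauge, the linearization in $(\ba,v)$ of \eqref{eq:ext} and $\varpi=0$ is homotopic through Fredholm operators to the direct sum of $d_A^*\oplus d_A^+$, the complex-linear operators $D_A$ and $\nabla^*\nabla$, and the zero map $V\to V'$. Its real index in charge $\ell$ is therefore $2r+8\ell-2\ell=2r+6\ell$. By \cite{Don}, its determinant line is orientable, and an orientation in charge zero determines one in every charge by grafting standard instantons. At the background we use the canonical orientation of the invertible fixed part and the complex orientation of the moving part.

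Transversality is obtained as follows. The linearization extends to a Fredholm operator from $L^2_1\oplus L^2_1\oplus L^2_2$ to $L^2$, and by elliptic regularity it suffices to prove surjectivity there. Since $\TT$ acts freely on the sphere, the values of the $f_i$ at a given $(y,u)$ are arbitrary. By \eqref{eq:ae}, the variations of $f_1$ span a dense subspace of $L^2$. The Sard--Smale theorem now shows that, for generic $f_i$, the solutions in every charge form regular, oriented manifolds.

Each unit of lost charge lowers the dimension by six. Hence the solutions of charge $\ell$ map to $P\times\CC\PP^N$ as a pseudocycle \cite[Section 6.5]{MS}, of codimension $2(M-r-3\ell)$. The dual cohomology classes are compatible as $N$ increases and define an element of $H^*(P;\QQ)[\nu]$, where $\nu$ is the hyperplane class. Setting $\nu=1$ gives
\[
I_\ell(\bX,\LL)\in H^*(P;\QQ).
\]
When $P$ is a point, we write $I_\ell(\bX)$ and put $Z(\bX):=\sum_{\ell\ge0}I_\ell(\bX)t^\ell$.

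\begin{prop}\label{prop:invariance}
Local problems exist for every $(\bX,\LL)$, and $I_\ell(\bX,\LL)$ depends only on $\ell$ and the isomorphism class of $(\bX,\LL)$. It is natural under pullback by smooth maps $P'\to P$. Moreover, $I_0(\bX)=1$ and $Z(\bX_1\sqcup\bX_2)=Z(\bX_1)Z(\bX_2)$.
\end{prop}

\begin{proof}
A path of local problems, with $\epsilon$ and $\pi$ chosen for the whole path, gives a bordism of pseudocycles. Given two choices $\pi$ and $\pi'$, the path $(\pi,\lambda\pi')$, $0\le\lambda\le1$, shows that adjoining $\pi'$ multiplies the class by a power of $\nu$. So $I_\ell$ is independent of $\pi$. Choosing $\pi$ without zeros on $\epsilon'\le\varrho\le\epsilon$ shows that it is independent of $\epsilon$.

Let $\sD_y$ be the fixed part of the linearization of \eqref{eq:ext} in $(\xi,v)$ at the background. It is surjective, and $d\varpi$ maps the bundle $\Ker\sD$ isomorphically to $V'$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\Ker\sD$. Linear interpolation from $\varpi$ to $d\varpi\circ\Pi(\xi,v)$ is a path of local problems. We may therefore assume that the finite-dimensional equation is
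\begin{equation}\label{eq:canonical}
\Pi(\xi,v)=0.
\end{equation}
Conversely, any $\omega$ for which the background solves \eqref{eq:ext} and $\sD$ is surjective defines a local problem by \eqref{eq:canonical}.

Now add a new unknown $v''$ in a vector space $V''$, and add $\lambda\iota(v'')$ to $\omega$, where $\iota$ is a linear map to smooth $\TT$-fixed sections. At $\lambda=0$, equation \eqref{eq:canonical} says that $v''=0$. So this \emph{stabilization} does not change $I_\ell$. Any compact family of operators $\sD$ becomes surjective after one stabilization, which proves existence.

Given two problems, stabilize so that they have the same $V$. Write each $\omega$ as its value at the background plus a remainder. Interpolate linearly between the geometric data, the backgrounds, and the remainders, and stabilize once more. This gives a path of local problems, and proves independence. Naturality follows by pulling back a problem and a perturbation whose strata are transverse to the given map.

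For $\ell=0$, choose $\pi$ injective on the kernel of the moving part, and $\epsilon$ small. The background is then the only unperturbed solution with $\pi=0$. Its obstruction space has weight one and complex dimension $M-r$, so the class is $\nu^{M-r}$.

For a disjoint union, use the product problem, with each $\pi_i$ vanishing only where $\varrho_i<\epsilon/2$. The solution set is the union over $\ell_1+\ell_2=\ell$ of the fiber products over $\CC\PP^N$. Negative $\ell_i$ do not occur for small $\epsilon$, by Proposition \ref{prop:compact}. The dual classes therefore multiply.
\end{proof}

\subsection{The links of the Seiberg--Witten strata}
Return to the setting of Theorem \ref{thm:known}. Given $\fs$, write $\ft=\fs\otimes E$, and put $L=\det E$ and $\bX=(X,\fs,L)$. Then $E$ has charge $\ell=\ell(\ft,\fs)$.

\begin{prop}\label{prop:link}
Suppose that $d_a+n_a=1$, so that $\sM_\ft/S^1$ is a curve away from the fixed set. Then $F_\fs$ has arbitrarily small compact neighborhoods whose boundaries meet this curve transversely in a finite set $\bL_{\ft,\fs}$, and
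\[
\#\bL_{\ft,\fs}=
\begin{cases}
0&\text{if $[M_\fs]=0$ in $H_*(\sB_\fs;\QQ)$},\\
\pm(-1)^{o(\fs)}SW_X(\fs)\,I_\ell(\bX)&\text{if $\dim M_\fs=0$}.
\end{cases}
\]
The sign $\pm$ depends only on $e(X)$, $\sigma(X)$, and $\La^2$.
\end{prop}

\begin{proof}
Take $P=M_\fs$, let $\LL$ be the universal line bundle, and take the universal family of reducible monopoles as background. We first describe a neighborhood of $F_\fs$ by a local problem.

The map $[B,\Psi]\mapsto\Psi\Psi^*$ is injective on $M_\fs$. Indeed, if $\Psi'\Psi'^*=\Psi\Psi^*$, then $\Psi'=g\Psi$ with $|g|=1$ on the dense set where $\Psi\neq0$. The Dirac equations give $B'=B-g^{-1}dg$ there, so $B'-B$ is closed on $X$. On any ball, write $B'-B=-g_0^{-1}dg_0$. Then $\Psi'$ and $g_0\Psi$ solve the same Dirac equation and are proportional on an open set, hence on the ball by unique continuation. So $g$ extends to a gauge transformation. The linearized argument shows that the map is an immersion.

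Finitely many inner products with $\Psi\Psi^*$ therefore embed $M_\fs$ in a Euclidean space. Applying the same inner products to $\tr_E(\Phi\Phi^*)$ and projecting from a tubular neighborhood defines a point $\by(\Phi)\in M_\fs$ for all monopoles near $F_\fs$. Now let $V=\CC$ and $V'=\CC\oplus TP$, and set
\[
\omega=(0,0,\diag(v,\bar v)),\qquad
\varpi=\big(\langle\gamma^*\Phi-\Phi_y,\Phi_y\rangle_{L^2},\ \exp_y^{-1}\by(\Phi)\big).
\]
The equations say that $(A,\Phi)$ is a monopole, that $y=\by(\Phi)$, and that $\gamma$ is a normalized eigensection of $\nabla^*\nabla$ on $\Hom(\LL_y,E)$ with eigenvalue $v$.

At the background, the kernel of this Laplacian is one-dimensional, because $c_1(L)\equiv w\pmod2$ is not torsion. As monopoles approach $F_\fs$, the lowest eigenvalue tends to zero, as one sees by cutting off the parallel section near the bubbles. The next eigenvalue stays bounded away from zero. Otherwise Proposition \ref{prop:compact} would yield two orthonormal parallel sections in the limit. So every ideal monopole near $F_\fs$ determines a unique $(y,v,\gamma)$ with $v$ small, nondegenerately and continuously, and $\varrho\to0$ as it approaches $F_\fs$. Conversely, solutions with $\varrho\to0$ approach $F_\fs$ by Proposition \ref{prop:compact}.

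The same nondegeneracy, the regularity of $M_\fs$, and the fact that $\by$ is a retraction show that the fixed part of the linearization is an isomorphism. We thus have a local problem whose ideal solutions with $\varrho\le\epsilon$ form a compact neighborhood of $F_\fs$. Choose $\epsilon$ to be a regular value of $\varrho$ on the curve, and let $\bL_{\ft,\fs}$ be the level set. It is finite because the lower levels contain only fixed points.

We have $\dim P+2r+6\ell=2$. For $N=M-1$, the system \eqref{eq:pert} therefore has finitely many solutions, with signed count $\langle I_\ell(\bX,\LL),[P]\rangle$. Replace its last equation by $\pi=Ru+f_3$ with $R\ge0$, and let the perturbations depend on $R$. There are no solutions for large $R$, so we obtain a compact one-manifold with boundary on $\{R=0\}$ and $\{\varrho=\epsilon\}$. For zero perturbation, the solutions on $\{\varrho=\epsilon\}$ are the points of $\bL_{\ft,\fs}$, with $R=|\pi|$ and $u=\pi/|\pi|$. They are regular, so they persist under small perturbations.

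Both the global and the local orientation are transported from charge zero by grafting. The equations for $(v,\gamma)$ are complex linear. Theorem \ref{thm:known}(4) thus gives
\[
\#\bL_{\ft,\fs}=\pm(-1)^{o(\fs)}\langle I_\ell(\bX,\LL),[M_\fs]\rangle .
\]
The bundle $\LL$ is pulled back from the universal bundle over $\Jac(X)\times\CC\PP^n\times X$ for large $n$. By naturality, the last pairing is a linear function of $[M_\fs]\in H_*(\sB_\fs;\QQ)$. Both cases follow.
\end{proof}

\section{Excision and bordism}\label{sec:excision}
In this section $P$ is a point.

\subsection{Cutting and pasting}
Suppose that $X$ contains two disjoint collars, each identified with the product of a closed, oriented three-manifold $Y$ and an interval. Suppose that on both collars $L$ is trivialized and $\fs$ is pulled back from the same spin$^c$ structure on $Y$. Cut both collars along a slice and reglue them crosswise to obtain $\bX'$.

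\begin{prop}\label{prop:excision}
$Z(\bX)=Z(\bX')$.
\end{prop}

\begin{proof}
Fix $\ell$. Take $\tau$, $\vartheta$, and the background spinor to be zero. On the collars, use the same product metric and spin connection, and the trivial connection on $L$. The value $\omega^0$ of $\omega$ at the background then vanishes on the collars.

Choose $4\ell+2$ disjoint subintervals, which we may take to have length two. Over the $j$-th lies a \emph{slot} $T_j$, consisting of two copies of $T=Y\times[-1,1]$. Choose functions $0\le\chi_j\le1$ of the interval coordinate, with disjoint supports in the collars and with $\chi_j=1$ near $T_j$. For $J\subset\{1,\dots,4\ell+2\}$, let $\bX_J$ be obtained by regluing crosswise along the middle slices of the $T_j$ with $j\in J$. Then $\bX_J\cong\bX$ for $|J|$ even and $\bX_J\cong\bX'$ for $|J|$ odd. Off the middle slices, all the $\bX_J$ are identified.

\smallskip\noindent
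\emph{Step 1: A term that forces solutions to vanish.}
Let $s$ be the coordinate on $[-1,1]$. On $T$, the linearization of $\fF$ is exactly \eqref{eq:lin}. Its first-order part has the form $\partial_s+B$, with $B$ self-adjoint and elliptic on $Y$. Define boundary operators $B_\mp$ at $s=\mp1$ as follows. On the first-order fields, they are the projections to the non-negative and the negative spectral subspace of $B$, respectively. On the scalar field they are the restriction maps. By separation of variables, this linear boundary value problem is an isomorphism. Hence $(\fF,B_-,B_+)$ is an equivariant local diffeomorphism at $\xi=0$.

For small boundary data $g$, let $\xi_\pm(g)$ be the small solution of $\fF(\xi)=0$, $B_\pm\xi=g$, $B_\mp\xi=0$. Choose cutoffs $\theta_\pm(s)$, equal to one near $s=\pm1$ and supported in $\pm s>\frac12$, and put
\[
\Omega_\pm(g):=\fF(\theta_\pm\xi_\pm(g)).
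\]
This section is supported in the support of $d\theta_\pm$. By interior regularity it is smooth, and depends smoothly on $g$ in every $C^m$ norm. Multiplying by a cutoff in $\|g\|$, we extend $\Omega_\pm$ to all $g$ as a map that is bounded in $C^\infty$.

Suppose that $\xi$ is small on $T$ and $\fF(\xi)=\Omega_-(B_-\xi)+\Omega_+(B_+\xi)$. Then
\begin{equation}\label{eq:cut}
\xi=\theta_-\xi_-(g_-)+\theta_+\xi_+(g_+),\qquad g_\pm=B_\pm\xi,
\end{equation}
because the two sides have the same image under $(\fF,B_-,B_+)$. In particular, $\xi=0$ for $|s|\le\frac12$. Write $\Omega_j(\xi)$ for $\Omega_-(B_-\xi)+\Omega_+(B_+\xi)$ on the two cylinders of $T_j$. Each summand depends only on the data at one end, so $\Omega_j$ is given by the same formula on every $\bX_J$.

\smallskip\noindent
\emph{Step 2: The deformed equations.}
For $\beta\in[0,1]^{4\ell+2}$, consider on $\bX_J$ the term
\begin{equation}\label{eq:deformed}
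\omega=\omega^0+\iota(v)+\sum_j\beta_j\Omega_j(\xi).
\end{equation}
On a slot, the linearized equation can be solved for any right-hand side with $B_\pm\xi=0$, and then the derivative of $\Omega_j$ contributes nothing. So sections supported off the slots span the cokernel. We can thus choose one finite-dimensional $V$ and one map $\iota$, with values supported off the slots, making the fixed part $\sD_{J,\beta}$ of the linearization at the background surjective for all $J$ and $\beta$. Impose \eqref{eq:canonical}, using the projection $\Pi_{J,\beta}$ onto $\Ker\sD_{J,\beta}$.

For an ideal configuration with bubbles $x_i$, put
\[
\sE_j:=\frac1{8\pi^2}\int\chi_j\tr(F_A\wedge F_A)+\sum_i\chi_j(x_i).
\]
Fix a smooth $b:\RR\to[0,1]$ with $b=1$ on $(-\infty,\frac14]$ and $b=0$ on $[\frac12,\infty)$. We let $\beta$ depend on the configuration by
\[
\beta_j=\lambda\,b(\sE_j),\qquad0\le\lambda\le1.
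\]
At $\lambda=0$ this is a local problem.

In \eqref{eq:pert}, choose $\pi$ and the perturbations to be the same for all $J$, as follows. Define $\pi$ by sections supported off the middle slices; these are dense in $L^2$. Take $f_2$ to be the image under $\Pi_{J,\beta}$ of a pair consisting of such a section and an element of $V$. Take
\[
f_1=f_{1,0}+\sum_j(1-\beta_j)f_{1,j},
\]
where $f_{1,0}$ is supported off the slots, and $f_{1,j}$ is supported in the interior of $T_j$ off its middle slices.

\smallskip\noindent
\emph{Step 3: The deformed equations still compute $I_\ell$.}
The terms $\omega+f_1$ are bounded in $C^\infty$, so Proposition \ref{prop:compact} applies. In particular, a sequence of ideal solutions with $\varrho\to0$ subconverges to the background with $\ell$ bubbles, and the $\sE_j$ converge. The background is flat on the collars. It follows that, for small $\epsilon$, every ideal solution with $\varrho\le\epsilon$ satisfies:
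\begin{enumerate}
\item[(a)] $\sum_j\sE_j<\ell+\frac12$, so that $\sE_j<\frac14$ for some $j$;
\item[(b)] if $\sE_j\le\frac12$, then a fixed neighborhood of $T_j$ contains no bubble, and $\xi$ is as small as we please there in any given $C^m$ norm.
\end{enumerate}
By (b), the terms $\beta_j\Omega_j$ pass to Uhlenbeck limits, so the space of ideal solutions is compact. Lemma \ref{lem:isolation} holds with the same proof, the inverse function theorem being applied with $\beta$ as a compact parameter.

For transversality, the perturbations span a dense subspace of $L^2$ off the slots with $\beta_j=1$. On such a slot, $d\beta_j=0$ and $\xi$ is small. We can therefore solve the linearized equation there, for any right-hand side, by a variation annihilated by $B_\pm$. So the universal linearization is again surjective.

The equations on a lower stratum now depend on the positions of the bubbles in the collars. Each bubble adds at most four parameters and removes at least six dimensions. The lower strata thus still have codimension at least two. Varying $\lambda$ gives a bordism of pseudocycles, so the equations with $\lambda=1$ compute $I_\ell(\bX_J)$. The index $r$ is a characteristic number and is the same for all $J$. Take $M$ large and $N=M-r-3\ell$, with perturbations generic for all $J$. Then $I_\ell(\bX_J)$ is the signed count of a finite set.

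\smallskip\noindent
\emph{Step 4: An involution.}
Let $\ba$ be a point of this set. By (a), there is a least $j$ with $\beta_j=1$. On $T_j$ the terms $\omega^0$, $\iota(v)$, and $f_1$ vanish, so (b) gives \eqref{eq:cut}. Thus $\gamma$ identifies $\ba$ with the background on the middle half of $T_j$. Cut and reglue there to obtain a configuration $\ba'$ on $\bX_{J'}$, where $J'$ is the symmetric difference of $J$ and $\{j\}$.

This operation preserves the charge, $\varrho$, $\pi$, every $\sE_k$, and the differential equations. By the linearization of \eqref{eq:cut}, the elements of $\Ker\sD_{J,\beta}$ also vanish on the middle half of $T_j$. Hence $\Pi_{J,\beta}=\Pi_{J',\beta}$, and $\ba'$ is a solution with the same $(u,v)$. The map $(J,\ba)\mapsto(J',\ba')$ is an involution which changes the parity of $|J|$.

We check that $\ba$ and $\ba'$ have the same sign. Fix the gauge on $T_j$ by $\gamma$, and elsewhere by the Coulomb condition for gauge transformations that are trivial on $T_j$. This prescription is the same on $\bX_J$ and $\bX_{J'}$. Linearize, with $\beta$ held fixed, at any configuration of the form \eqref{eq:cut} on $T_j$. A variation satisfying the linearized equations on $T_j$ vanishes on its middle half. After stabilizing by finitely many sections supported off $T_j$, the operators on $\bX_J$ and $\bX_{J'}$ are therefore surjective with the same kernel. This identifies their determinant lines, continuously in the configuration. At $\ba$ it matches the canonical trivializations of the two invertible linearizations; the finite-rank terms involving $d\beta$ agree and do not affect this.

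Since $\epsilon$ is small, $\ba$ has non-negative relative Chern number on each component of the complement of $T_j$. Deform it through configurations of the above form, shrinking $g_\pm$ to zero, to the background with standard instantons grafted in away from the slots. Grafting is local, so it commutes with the identification and reduces the comparison to the background. There the identification matches the two invertible fixed parts and is complex linear on the moving parts. It therefore preserves orientations.

We conclude that $\sum_J(-1)^{|J|}I_\ell(\bX_J)=0$, that is, $I_\ell(\bX)=I_\ell(\bX')$.
\end{proof}

\subsection{The universal formula}
\begin{thm}\label{thm:universal}
There are series $F_1,\dots,F_5\in1+t\QQ[[t]]$ such that, for every $\bX$,
\[
Z(\bX)=F_1^{\chi_h(X)}F_2^{c(X)}F_3^{K\cdot\La}F_4^{\La^2}F_5^{K^2-c_1^2(X)}.
\]
\end{thm}

\begin{proof}
The series $\psi(\bX):=\log Z(\bX)$ is additive under disjoint union. Let $\psi_S$ and $\psi_k$ be its values on $S^4$ and $S^k\times S^{4-k}$, with $L$ trivial and $\fs$ induced by a spin structure.

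Suppose that $\bX'$ is obtained from $\bX$ by attaching a five-dimensional $k$-handle, $1\le k\le4$, over which $\fs$ and $L$ extend. These data are trivial on the handle. The surgery replaces $S^{k-1}\times B^{5-k}$ by $B^k\times S^{4-k}$, and the double of the latter is $S^k\times S^{4-k}$. Crosswise regluing along $S^{k-1}\times S^{4-k}$ therefore turns $X\sqcup(S^k\times S^{4-k})$ into $X'\sqcup S^4$. By Proposition \ref{prop:excision},
\[
\psi(\bX')-\psi(\bX)=\psi_k-\psi_S.
\]
The surgery from $S^4\sqcup S^4$ to $S^4$ gives $\psi_1=0$, and so $\psi_3=0$. The surgery from $S^1\times S^3$ to $S^4$ gives $\psi_2=2\psi_S$. Also $\psi_4=2\psi_S$. Thus $\psi_k=\frac12e(S^k\times S^{4-k})\psi_S$ in every case.

It follows that $\psi(\bX)-\frac12e(X)\psi_S$ is unchanged by all these surgeries, and by adding or removing $S^4$. It therefore defines a homomorphism $\Omega_4^{{\rm Spin}^c}(B{\rm U}(1))\to t\QQ[[t]]$. Rationally, this bordism group is detected by $\sigma$, $K^2$, $K\cdot\La$, and $\La^2$. So $\psi$ is a linear combination of these numbers and $e$, which is the assertion.
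\end{proof}

\section{The one-dimensional cobordism}\label{sec:relation}
For an integer $p\ge1$, define
\begin{equation}\label{eq:Rp}
R_p(\kappa):=\kappa\prod_{j=1}^{p-1}(\kappa-p+2j)=\kappa^p-\binom p3\kappa^{p-2}+\cdots .
\end{equation}

\begin{thm}\label{thm:relation}
Let $X$ be as in Theorem \ref{thm:main}, with $p:=c(X)-4\ge1$, and let $w_0$ be characteristic. If $\La^2=6-p-4\chi_h(X)$ and $w=\La+w_0$ is admissible, then
\begin{equation}\label{eq:relation}
\sum_\fs(-1)^{o(\fs)}SW_X(\fs)\,R_p(c_1(\fs)\cdot\La)=0.
\end{equation}
\end{thm}

\begin{proof}
Write $n=\chi_h(X)$ and take $p_1=2-3n$. This is allowed, because $w^2\equiv\sigma-\La^2\equiv n+2\pmod4$. Then $d_a=-2$ and $n_a=3$. By Theorem \ref{thm:known}, there are no ideal anti-self-dual connections, and the lower levels contain only fixed points. Removing neighborhoods of the $F_\fs$ from $\sM_\ft/S^1$ leaves a compact, oriented curve, so $\sum_\fs\#\bL_{\ft,\fs}=0$.

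By simple type and Proposition \ref{prop:link}, only the $\fs$ with $K^2=c_1^2(X)$ contribute. For these, $\kappa:=K\cdot\La$ satisfies $\kappa\equiv p\pmod 2$ and $\ell(\ft,\fs)=-\frac12(p+\kappa)$. On $p+2\ZZ$, define
\[
\phi_n(\kappa):=\text{the coefficient of $t^{-(p+\kappa)/2}$ in }
(F_1F_4^{-4})^nF_2^{p+4}F_3^\kappa F_4^{6-p},
\]
and $\tilde\phi_n(\kappa):=\phi_n(\kappa)+(-1)^p\phi_n(-\kappa)$. Proposition \ref{prop:link}, Theorem \ref{thm:universal}, and the symmetry \eqref{eq:parity} give
\begin{equation}\label{eq:phi}
\sum_\fs(-1)^{o(\fs)}SW_X(\fs)\,\tilde\phi_n(c_1(\fs)\cdot\La)=0.
\end{equation}
Note that $\tilde\phi_n(\kappa)=0$ for $|\kappa|<p$, that $\tilde\phi_n=\phi_n$ for $\kappa\le-p$, and that $\tilde\phi_n(-p)=1$.

We determine $\tilde\phi_n$ first for $n\in\{2,3\}$. Apply \eqref{eq:phi} to the blow-up of $E(n)$ at $p+4-n$ points. Its series is $\pm\prod_{i=1}^{p+2}2\sinh\langle\eps_i,h\rangle$, where the $\eps_i$ are the exceptional classes together with, for $n=3$, the fiber class. The lattice contains a hyperbolic pair $f_1,f_2$ orthogonal to the exceptional classes, the fiber, and a section.

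Let $\lambda_1,\dots,\lambda_{p+2}$ be integers with sum congruent to $p$ modulo two. Choose a class orthogonal to $f_1,f_2$ whose pairing with $\eps_i$ is $\lambda_i$. Its square has the parity of $p$, so adding a suitable $f_1+kf_2$ gives a class $\La$ with $\La^2=6-p-4n$. The class $w$ is odd on $f_2$, hence admissible, since the manifold is simply connected. With $(\partial_\lambda g)(\kappa):=g(\kappa+\lambda)-g(\kappa-\lambda)$, equation \eqref{eq:phi} reads
\[
(\partial_{\lambda_1}\cdots\partial_{\lambda_{p+2}}\tilde\phi_n)(0)=0.
\]

Take $\lambda_1=\dots=\lambda_{p+1}=1$ and let $\lambda_{p+2}$ be any odd integer. The function $\partial_1^{p+1}\tilde\phi_n$, defined on the odd integers, is odd. The last equation therefore says that it vanishes. Hence $\tilde\phi_n$ is a polynomial of degree at most $p$. It has parity $(-1)^p$ and vanishes at the $p-1$ points of $p+2\ZZ$ with $|\kappa|<p$. Thus
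\begin{equation}\label{eq:phiR}
\tilde\phi_n=R_p/R_p(-p).
\end{equation}

In particular, $\phi_2=\phi_3$. If $F_1F_4^{-4}=1+at^\ell+\cdots$ with $a\ne0$ and $\ell\ge1$, then $\phi_3-\phi_2$ would equal $a$ at $\kappa=-p-2\ell$. So $F_1F_4^{-4}=1$, and $\phi_n$ is independent of $n$. Therefore \eqref{eq:phiR} holds for every integer $n$, and \eqref{eq:phi} becomes \eqref{eq:relation}.
\end{proof}

\section{Cohomology classes and the cobordism formula}\label{sec:classes}
We now prove the formula stated conditionally as \cite[Theorem 3.2]{FL7}. Let $x\in H_0(X;\ZZ)$ be the positive generator.

\begin{thm}\label{thm:cobordism}
There are universal coefficients $a_{i,j,k}=a_{i,j,k}(\chi_h,c_1^2,K\cdot\La,\La^2,m)$ with the following property. Let $X$ be standard of Seiberg--Witten simple type, and let $w-\La$ be characteristic. Suppose that $0\le2m\le\delta<\La^2+c(X)+4\chi_h(X)$ and $\delta\equiv-w^2-3\chi_h(X)\pmod4$. Then
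\[
D_X^w(h^{\delta-2m}x^m)=\sum_\fs(-1)^{o(\fs)}SW_X(\fs)
\sum_{i+j+2k=\delta-2m}a_{i,j,k}\langle K,h\rangle^i\langle\La,h\rangle^jQ_X(h)^k,
\]
where $K=c_1(\fs)$.
\end{thm}

The sign in \cite{FL7} differs from $(-1)^{o(\fs)}$ by $(-1)^{\La^2}$, which can be absorbed in the coefficients.

\begin{proof}
We recall the geometric representatives of \cite[Section 2]{KM} and \cite[Section 3]{FL2b}. Up to fixed rational multiplicities, the class $\mu(\Sigma)$ of a surface is represented by the zeros of a section of a line bundle, and $\mu(x)$ by the locus where two sections of a complex rank-three bundle are dependent. The class $\mu_c$ of the circle action is represented by the zeros of a section of a line bundle of weight $\pm1$. Each condition depends only on the restriction of the fields to a compact domain, its \emph{support}. The conditions whose supports contain any given point have total real codimension at most four.

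\smallskip\noindent
\emph{Step 1: Local invariants with insertions.}
For a monomial $z$ in surfaces and points, add the corresponding conditions to \eqref{eq:pert}. Let the sections depend on $(y,u)$ and on the restriction of $\ba$ to the support. By \eqref{eq:ae} the gauge group acts freely on these restrictions, so generic sections are transverse. On a lower stratum, discard the conditions whose supports contain a bubble. Each bubble then releases at most four dimensions and removes at least six. We again obtain a pseudocycle, and a class $I_\ell(\bX,\LL;z)$. Linear interpolation shows that it is independent of the sections and supports.

The proof of Proposition \ref{prop:invariance} applies unchanged. So does that of Proposition \ref{prop:excision} when the collars miss the supports, since no bubble then lies in both a collar and a support. The line bundle of $\mu_c$ is pulled back from $\CC\PP^N$, so inserting $\mu_c$ only multiplies the class by $\pm\nu$.

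The invariant is linear in the homology class of each surface. To see this, take $P$ to be a point, omit the condition for $\Sigma_1$, and choose $N$ so that the solution space has dimension two. By the dimension count, its ideal points have their bubbles in a fixed union of small balls, around the points of $z$ and the intersection points of the other surfaces. Let $X^\circ$ be the complement of slightly larger balls. The solution space is a pseudocycle in the space of restrictions of configurations to $X^\circ$, with the parameter $u$ included. For $\Sigma_1\subset X^\circ$, the invariant is the pairing of this pseudocycle with $\mu(\Sigma_1)$. This is linear in $[\Sigma_1]\in H_2(X^\circ)=H_2(X)$.

\smallskip\noindent
\emph{Step 2: The universal formula.}
Put $Z(\bX;h):=\sum_{\ell,k}t^\ell s^kI_\ell(\bX;h^k)/k!$. This series has constant term one and is multiplicative under disjoint union. For integral $h$, regard $h$ as the dual of a second line bundle. If that bundle extends over a handle, then surfaces representing $h$ can be chosen to miss the surgery. The proof of Theorem \ref{thm:universal} now applies to $\Omega_4^{{\rm Spin}^c}(B{\rm U}(1)^2)$, whose additional characteristic numbers are $\langle K,h\rangle$, $\langle\La,h\rangle$, and $Q_X(h)$. Multiplying $h$ by an integer has the same effect as rescaling $s$. Hence, for universal $G_i\in\QQ[[t]]$,
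\[
Z(\bX;h)=Z(\bX)\exp\big(sG_1\langle K,h\rangle+sG_2\langle\La,h\rangle+s^2G_3Q_X(h)\big).
\]
By polynomiality this holds for all real $h$. If $X$ is connected, we can move the $m$ points of $z$ into a ball and exchange that ball with one in $S^4$ by excision. Inserting $x^m$ therefore multiplies $Z(\bX;h)$ by a universal series in $t$.

\smallskip\noindent
\emph{Step 3: The cobordism.}
Suppose first that $w$ is admissible. Choose $\ft$ with $d_a=\delta$, so that $n_a=\frac14(\La^2+c+4\chi_h-\delta)>0$. By \cite[Corollary 3.18 and Proposition 3.29]{FL2b}, the representatives of $z=h^{\delta-2m}x^m$ and $\mu_c^{n_a-1}$ cut out an oriented curve in $\sM_\ft/S^1$. Its closure meets the lower levels only at fixed points, and it meets the link of the anti-self-dual stratum in $2^{n_a-1}D^w_X(z)$ points, counted with signs and multiplicities.

After multiplication by positive functions, the sections defining these representatives extend continuously by zero over the restrictions on which they were undefined. We may then use small perturbations of them in Step 1. The proof of Proposition \ref{prop:link} applies to the cut-down curve and gives the same conclusion, with $I_\ell(\bX;z)$ in place of $I_\ell(\bX)$ and a sign that may also depend on $n_a$. Here $\ell=\frac14(\delta+(K-\La)^2+3\chi_h)$. Summing over the ends of the curve and using Step 2 gives a formula of the required form.

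For arbitrary $w$, use $D_X^w(z)=D_{\widetilde X}^{w+\eps}(z\,\eps^*)$, where $\eps^*$ is the homology class of the exceptional sphere \cite[Section 2]{KM}. The class $w+\eps$ is admissible, and the hypotheses hold for $\widetilde X$, $\La$, and $\delta+1$. Take the term linear in $\eps^*$ in the formula just proved, and combine the contributions of $K+\eps$ and $K-\eps$. The result has the stated form, with coefficients independent of $X$ and $w$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
We identify $H^2(X;\CC)$ with $H_2(X;\CC)$, and write $\bS_i$ for the homogeneous part of $\bS_X$ of degree $i$. We first extend Theorem \ref{thm:relation} to complex classes.

\begin{lem}\label{lem:dense}
Let $X$ be as in Theorem \ref{thm:main}, with $p=c(X)-4\ge1$, and suppose that $X$ is a five-fold blow-up. Then \eqref{eq:relation} holds for every $\La\in H^2(X;\CC)$ with $\La^2=6-p-4\chi_h(X)$. Moreover, $Q_X$ divides $\bS_p$.
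\end{lem}

\begin{proof}
Put $a=6-p-4\chi_h(X)$. After the first three blow-ups, the lattice $H^2/\text{torsion}$ is odd and indefinite with $b^+\ge2$ and $b^-\ge3$, so it splits off two hyperbolic planes. Let $f_1,f_2$ be a hyperbolic pair spanning the first plane, and let $H$ be their orthogonal complement in $H^2(X;\ZZ)/\text{torsion}$. Using the second plane and the fourth exceptional class, choose $\lambda_0\in H$ with $\lambda_0^2=a$ that is orthogonal to the fifth exceptional class $\eps$.

For every integer $k\ge1$ and every $\lambda\in\lambda_0+2kH$, the class
\[
\La=kf_1+\frac{a-\lambda^2}{2k}f_2+\lambda
\]
is integral, has square $a$, and has even pairing with $\eps$. So $\La+w_0$ is admissible. These classes are Zariski dense in the quadric $Q_X=a$. By Theorem \ref{thm:relation}, the left-hand side of \eqref{eq:relation}, as a polynomial in $\La$, is divisible by $Q_X-a$. It has degree at most $p$, and its part of degree $p$ is $p!\,\bS_p$. Hence $Q_X$ divides $\bS_p$.
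\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:blowup}, the assertion holds for $X$ if and only if it holds for a blow-up. We may thus assume that Lemma \ref{lem:dense} applies, that $p=c(X)-4\ge2$, and that $6-p-4\chi_h(X)<0$. By \eqref{eq:parity}, it suffices to prove that $\bS_i=0$ for $i\le p$ with $i\equiv p\pmod2$.

Blow up $p$ more times, and let $y_1,\dots,y_p$ be the linear forms given by the new exceptional classes. By Lemma \ref{lem:dense} and \eqref{eq:blowup}, the part of degree $p$ of
\[
\bS_X(h)\prod_{j=1}^p\frac{\sinh y_j}{y_j}
=\bS_X(h)\exp\Big(\sum_{k\ge1}\alpha_k\sum_{j=1}^py_j^{2k}\Big)
\]
vanishes whenever $\sum_jy_j^2=Q_X(h)$. Here $\alpha_k$ is the coefficient of $y^{2k}$ in $\log(\sinh y/y)$. We have $\alpha_1=\frac16$, and the product formula for $\sinh$ shows that every $\alpha_k$ is non-zero.

The power sums $\sum_jy_j^{2k}$, $1\le k\le p$, take arbitrary complex values. Set the first equal to $Q_X(h)$, and extract the constant term and the terms linear in the others. We find that $\bS_X\exp(Q_X/6)$ has no terms of degree $p$, or of degree $p-2k$ with $k\ge2$. Therefore
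\begin{equation}\label{eq:almost}
\bS_i=0\quad\text{for }i<p-2,\qquad \bS_p=-\tfrac16Q_X\bS_{p-2}.
\end{equation}
It remains to prove that $\bS_{p-2}=0$.

Suppose that $\chi_h(X)\ne1$. By \eqref{eq:Rp} and \eqref{eq:almost}, the left-hand side of \eqref{eq:relation} equals
\[
p!\Big(\bS_p-\frac{p-2}6\bS_{p-2}\Big)(\La)=-\frac{p!}6(\La^2+p-2)\,\bS_{p-2}(\La).
\]
On the quadric of Lemma \ref{lem:dense}, we have $\La^2+p-2=4-4\chi_h(X)\ne0$. So the homogeneous polynomial $\bS_{p-2}$ vanishes on a non-zero level set of $Q_X$, and hence identically.

Suppose that $\chi_h(X)=1$. Let $\Box$ be the constant-coefficient Laplacian of $Q_X$, normalized by $\Box\exp\langle K,h\rangle=K^2\exp\langle K,h\rangle$. Simple type gives $\Box\bS_X=c_1^2(X)\bS_X$. Thus $\Box\bS_{p-2}=0$ and $\Box\bS_p=c_1^2(X)\bS_{p-2}$. Also,
\[
\Box(Q_X\bS_{p-2})=\big(2b^2(X)+4(p-2)\big)\bS_{p-2}.
\]
Applying $\Box$ to the second identity in \eqref{eq:almost} therefore gives
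\[
\big(3c_1^2(X)+b^2(X)+2p-4\big)\bS_{p-2}=0.
\]
Since $b^2=12\chi_h-c_1^2-2+2b^1$ and $p=\chi_h-c_1^2-4$, the factor is $14(\chi_h-1)+2b^1$. When $\chi_h=1$, this equals $2b^1=2(b^+-1)$, which is positive. Hence $\bS_{p-2}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:basic}]
By the Vandermonde determinant, a non-zero linear combination of $n$ distinct exponentials vanishes to order at most $n-1$. Theorem \ref{thm:main} thus gives $|B(X)|\ge c(X)-1$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Witten}]
By \cite[Theorem 1.2]{FL7}, the formula in Theorem \ref{thm:cobordism} implies Witten's Conjecture for every standard four-manifold of Seiberg--Witten simple type that has superconformal simple type. That deduction uses the gluing hypothesis only through the formula. Theorems \ref{thm:cobordism} and \ref{thm:main} supply both inputs.
\end{proof}

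\end{document}
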